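\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmi}{Theorem}
\newtheorem{conji}{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\cA}{\mathscr A}
\newcommand{\cC}{\mathscr C}
\newcommand{\cE}{\mathscr E}
\newcommand{\cF}{\mathscr F}
\newcommand{\cO}{\mathscr O}
\newcommand{\cR}{\mathscr R}
\newcommand{\cT}{\mathscr T}
\newcommand{\cW}{\mathscr W}
\newcommand{\bA}{\mathbf A}
\newcommand{\FF}{\mathbf F}
\newcommand{\GG}{\mathbf G}
\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
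\newcommand{\ZZ}{\mathbf Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Car}{\mathsf C}
\newcommand{\hX}{\widehat X}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\title{Frobenius liftability of smooth proper varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the smooth proper varieties in characteristic $p$, projective or not, which lift modulo $p^2$ together with Frobenius. They are exactly the varieties having a finite \'etale cover of degree prime to $p$ which is a toric fibration over a free quotient of an ordinary abelian variety by a $p$-group. The same holds for pairs. This extends the statement conjectured by Achinger, Witaszek and Zdanowicz beyond projective varieties and sharpens it to an equivalence. The proof is based on a study of the valuations compatible with a Frobenius lifting.
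\end{abstract}

\maketitle

\section{Introduction}

A smooth variety $X$ over an algebraically closed field $k$ of characteristic $p>0$ is \emph{$F$-liftable} if its absolute Frobenius extends to an endomorphism $\widetilde F$ of some flat lifting of $X$ over $W_2(k)$. For a reduced divisor $D$, the pair $(X,D)$ is \emph{$F$-liftable} if in addition $D$ has a flat lifting with $\widetilde F^*\widetilde D=p\widetilde D$. The basic examples are toric varieties and ordinary abelian varieties. A \emph{toric fibration} over $S$ is an $S$-scheme with an action of a torus over $S$, possibly non-split, which \'etale locally is the product of $S$ and a toric variety. Achinger, Witaszek and Zdanowicz made the following prediction.

\begin{conji}[{\cite[Conjecture~1]{AWZ1}}]\label{conj}
Every smooth projective $F$-liftable variety has a finite \'etale Galois cover whose Albanese morphism is a toric fibration.
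\end{conji}

They proved it for surfaces, and for Fano threefolds in large characteristic subject to a boundedness assertion \cite[Theorem~1]{AWZ2}. Other cases in the literature are varieties and pairs with numerically trivial canonical class \cite{MS,AWZ1}, and homogeneous spaces \cite{BTLM,AWZ1}. Kanemitsu and Watanabe treated varieties with nef tangent bundle (see Theorem~\ref{thm:KW}). Kawakami, Sarkar and Witaszek showed that $D$ is toric if $(\PP^n,D)$ is $F$-liftable \cite{KSW}.

Conjecture~\ref{conj} falls short of a classification in two ways. Its converse is false (Example~\ref{ex:ruled}), and it leaves out the non-projective varieties. Our main result settles both points.

\begin{thmi}[see \S\ref{ss:proof}]\label{thmi:main}
Let $X$ be a smooth proper variety over $k$ and let $D$ be a reduced divisor on $X$, possibly zero. The following are equivalent.
\begin{enumerate}[(1)]
\item The pair $(X,D)$ is $F$-liftable.
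\item There is a finite \'etale cover $X'\to X$ of degree prime to $p$ such that $X'$ is a toric fibration over the quotient of an ordinary abelian variety by a free action of a finite $p$-group, and the preimage of $D$ lies in the toric boundary.
\end{enumerate}
In particular, every smooth proper $F$-liftable variety satisfies the conclusion of Conjecture~\ref{conj}. It is toric if it is simply connected or rationally chain connected (for example, Fano).
\end{thmi}

The usual tools in this subject, Bott vanishing and rational curves of minimal degree, require an ample line bundle. A smooth complete toric threefold may have no nontrivial nef line bundle at all \cite{FP}, so a different approach is needed. We study the divisorial valuations $v$ which are \emph{compatible} with a Frobenius lifting, in the sense that $\xi=\frac1p\widetilde F^*$ preserves the forms with logarithmic poles along $v$. Their local structure turns out to be toric.

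\begin{thmi}[Theorem~\ref{thm:monomial}]\label{thmi:local}
At every closed point of a smooth variety with a Frobenius lifting, there are \'etale coordinates in which all compatible valuations are monomial. Their weights are the rational points of a rational polyhedral cone.
\end{thmi}

For instance, a compatible divisor automatically has normal crossings. A global analogue for endomorphisms of complex projective space is proved in \cite{MY}, also by an analysis of differential forms.

Compatible valuations also account for all the negativity of $X$: a curve on which the tangent bundle is not nef gives rise to one (Proposition~\ref{prop:curve}). Extracting sufficiently many of them restores projectivity.

\begin{thmi}[Theorem~\ref{thm:model}]\label{thmi:model}
A smooth proper variety $X$ with a Frobenius lifting has a locally toric modification $\hX\to X$, with compatible exceptional divisors, such that $\hX$ is projective.
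\end{thmi}

Here is how Theorem~\ref{thmi:main} follows. If there is no nontrivial compatible valuation, then $X$ is projective with nef tangent bundle, and \cite{KW} applies. Otherwise, suppose first that $X$ is simply connected and has no global $1$-forms (\S\ref{s:sc}). A Wronskian estimate determines the effective cone of $\hX$, and an argument in the style of Bott vanishing \cite{BTLM} then yields a $\GG_m$-action. Induction along its attracting cell produces the whole torus. We construct the abelian variety in \S\ref{s:alb}, and in \S\ref{s:galois} we find a toric structure preserved by a Sylow $p$-subgroup of the Galois group. The use of $\xi$-fixed forms comes from \cite{AWZ1}, and Lemma~\ref{lem:perm} is a variant of a theorem of De Clercq and Florence \cite{DCF}. Smoothness is used in an essential way, and we do not treat singular varieties.

\medskip
\noindent\emph{The field $k$ is always algebraically closed of characteristic $p>0$, and $q=p^e$ denotes a power of $p$.}

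\section{$F$-liftability and the Cartier operator}

Let $X$ be a smooth variety of dimension $n$ with function field $K$. We write $\Car$ for the Cartier operator.

\subsection{Cartier sections}

\begin{defin}
A \emph{Cartier section} on $X$ is an additive map $\xi$ from $\Omega^1_X$ to the sheaf of closed $1$-forms such that $\xi(f\alpha)=f^p\xi(\alpha)$ and $\Car\xi=\mathrm{id}$.
\end{defin}

A Frobenius lifting gives the Cartier section $\frac1p\widetilde F^*$ \cite{DI}. Conversely, a Cartier section defines the Frobenius lifting with structure sheaf
\begin{equation}\label{eq:lift}
\{(f,g)\in W_2\cO_X:\ \xi(df)=f^{p-1}df+dg\}
\end{equation}
and the Witt vector Frobenius (cf.\ \cite[Appendix]{MS}). We fix a Cartier section $\xi$. If a torus acts on $X$, then $\xi$ is invariant precisely when it multiplies weights by $p$.

The exterior powers of $\xi$, denoted by the same letter, are sections of $\Car$ on $j$-forms. In particular $\det\xi\neq0$. Define $\kappa\colon F_*\Omega^j_X\to\Omega^j_X$ by
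\[
\kappa(\alpha)\wedge\beta=\Car(\alpha\wedge\xi\beta)\qquad(\beta\in\Omega_X^{n-j}).
\]
This map agrees with $\Car$ on closed forms, so $\kappa\xi=\mathrm{id}$. For $j=0$ it is an $F$-splitting, which we call $\sigma$. For $f\in K^\times$ there is a unique $\lambda(f)\in K$ with
\[
\xi(\dlog f)=\dlog f+d\lambda(f),\qquad \sigma(\lambda(f))=0 .
\]
The map $\lambda$ is a homomorphism, and $f^p\lambda(f)$ is regular wherever $f$ is.

\begin{lemma}\label{lem:funct}
\begin{enumerate}[(a)]
\item The map $\xi$ induces Cartier sections on \'etale $X$-schemes, on retracts of $X$, and on smooth subvarieties whose conormal bundle is $\xi$-stable.
\item Let $\pi\colon X\to B$ be a morphism of smooth varieties. Suppose that $\cO_B=\pi_*\cO_X$, or that $\cO_B=(\pi_*\cO_X)^T$ for a torus $T$ preserving $\xi$. Then $K/k(B)$ is separable, and $\xi$ restricts to a Cartier section on $B$.
\end{enumerate}
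\end{lemma}

\begin{proof}
For a retract with inclusion $i$ and retraction $r$, take $i^*\xi r^*$. The rest of (a) is clear. In (b), the maps $\sigma$ and $f\mapsto f^p\lambda(f)$ preserve $\cO_B$, so only separability needs proof. Suppose that $\sum a_i^pb_i=0$, with $a_i\in K$ and with $b_i\in k(B)$ independent over $k(B)^p$. For each $j$ there is a $b\in k(B)$ with $\sigma(bb_i)=\delta_{ij}$. Multiplying by $b$ and applying $\sigma$ gives $a_j=0$.
\end{proof}

\subsection{Fixed forms}

Let $K^s$ be a separable closure of $K$ and let $M\subseteq\Omega^1_{K^s}$ be the Galois module of $\xi$-fixed forms. Since $\det\xi\ne0$, we have $M\otimes_{\FF_p}K^s=\Omega^1_{K^s}$. The elements $\theta\in M^\vee$ are vector fields satisfying $\theta(\xi\alpha)=\theta(\alpha)^p$. Fixed forms are closed and fixed by $\Car$, hence of the form $\dlog u$. Thus the fields $\theta$ commute and satisfy $\theta^p=\theta$.

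\begin{lemma}\label{lem:fixed}
\begin{enumerate}[(a)]
\item If $\Lambda\subseteq\Omega^1_K$ is a $\xi$-stable lattice over a discrete valuation ring of $K$, then $\theta(\Lambda)$ is integral over that ring for every $\theta\in M^\vee$.
\item Let $R$ be a strictly henselian local ring of $X$. The fixed vectors in the closed fiber of $\Omega^1_R$ lift uniquely to fixed elements of $\Omega^1_R$. In particular, regular fixed forms which are independent over $\FF_p$ are linearly independent at every point.
\item If moreover $R\subseteq K^s$ has dimension one and $\theta\in M^\vee$ kills $M\cap\Omega^1_R$, then $\theta(\Omega^1_R)$ has positive valuation.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the minimal value $\mu$ of a valuation on $\theta(\Lambda)$ satisfies $p\mu\geq\mu$. Part (b) holds because the equation $\xi\alpha=\alpha$ is \'etale. For (c), note that $\xi$ is nilpotent on the closed fiber of $\Omega^1_R$ modulo the span of its fixed vectors.
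\end{proof}

\subsection{Torsors under tori}\label{ss:torsor}

Suppose that $X$ is proper. Since $X$ is $F$-split, Frobenius is bijective on $H^i(X,\cO_X)$, so the sheaf $\ker\sigma\simeq d\cO_X$ has no cohomology. Hence for every divisor $\Gamma$ there is a unique $g_\Gamma\in K$ such that $\sigma(g_\Gamma)=0$ and $g_\Gamma-\lambda(x)$ is regular for every local equation $x$ of $\Gamma$.

Let $Y_\Gamma\to X$ be the $\GG_m$-torsor with function field $K(s)$ and local fiber coordinates $s/x$. The formula
\[
\xi(\dlog s)=\dlog s+dg_\Gamma
\]
defines the unique invariant extension of $\xi$ to $Y_\Gamma$. Taking fiber products, we extend $\xi$ to every torsor under a split torus.

\section{Valuations compatible with a Frobenius lifting}

\subsection{Compatible valuations}\label{ss:val}

By a \emph{valuation} of $K$, or of a separable algebraic extension of $K$, we mean a nonnegative rational multiple of a divisorial valuation, unless stated otherwise. Choose a $p$-basis $f_1,\dots,f_n$ consisting of a uniformizer (if $v\neq0$) and of lifts of a $p$-basis of the residue field $k(v)$. We extend $v$ to forms by $v(\sum a_I\dlog f_I)=\min v(a_I)$. This is independent of the choice. We have $v(d\alpha)\geq v(\alpha)$ and $\gr_v\Omega^j_K=\Omega^j_{\gr_vK}$. On $n$-forms, $v(\Car\alpha)\geq v(\alpha)/p$, and $\Car$ induces the Cartier operator of $\gr_vK$.

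\begin{defin}
A valuation $v$ is \emph{compatible} if $v(\xi\alpha)\geq pv(\alpha)$ for all $\alpha\in\Omega^1_K$. A prime divisor is compatible if its valuation is. A \emph{center} is the center of a nontrivial compatible valuation.
\end{defin}

\begin{lemma}\label{lem:val}
Let $v$ be compatible.
\begin{enumerate}[(a)]
\item We have $v(\kappa\alpha)\geq v(\alpha)/p$ and $v(\xi\alpha)=pv(\alpha)$. If the class $\bar\alpha$ of $\alpha$ in degree $s$ is closed, then the class of $\kappa\alpha$ in degree $s/p$ is $\Car\bar\alpha$.
\item We have $v(\lambda(f))\geq0$ for all $f\in K^\times$. If $X$ is proper, then $v(g_\Gamma)\geq0$ for all $\Gamma$.
\item The module $M$ is unramified at $v$, and it spans the lattice of forms of value $\geq0$ over the strict henselization.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the definition of $\kappa$ and from $\kappa\xi=\mathrm{id}$. It shows that $\xi$ has unit determinant on the lattice in (c), whence (c). For (b), we have $v(d\lambda(f))\geq0$, so $\lambda(f)=a^p+b$ with $v(b)\geq0$. Applying $\sigma$ gives $a=-\sigma(b)$.
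\end{proof}

Thus a prime divisor with local equation $x$ is compatible if and only if $\lambda(x)$ is regular. For $X$ proper this means $g_\Gamma=0$. It follows that $(X,D)$ is $F$-liftable if and only if all components of $D$ are compatible with some Cartier section: in \eqref{eq:lift}, one lifts $D$ by the equations $(x,x^p\lambda(x))$.

Suppose that a torus $T$ acts on $X$ and preserves $\xi$. Write $K=K^T(t_1,\dots,t_r)$ with algebraically independent eigenfunctions $t_i$. The invariant valuations are the Gauss extensions of valuations of $K^T$, with arbitrary rational values on the $t_i$. Compatibility can be tested on invariant forms, so it does not depend on these values. We call a change of these values a \emph{twist}. In particular, all twists of the trivial valuation are compatible.

\subsection{Monomial valuations}

Let $(R,\fm)$ be the henselization of $X$ at a closed point $x$. Let $\Sigma_x$ be the set of compatible valuations of $\Frac R$ which are nonnegative on $R$. These are the extensions, nonnegative on $R$, of the compatible valuations of $K$ whose center contains $x$.

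Given coordinates $x_1,\dots,x_n$ in $R$ or in $\widehat R$, and $w\in\QQ^n_{\geq0}$, let $v_w$ be the monomial valuation with $v_w(x_i)=w_i$. It is extended to forms by $v_w(\sum a_I\dlog x_I)=\min v_w(a_I)$, and it is compatible when $v_w(\xi(dx_i))\geq pw_i$ for all $i$. The weights satisfying these inequalities are the rational points of a rational polyhedral cone, since monomial ideals are finitely generated.

\begin{thm}\label{thm:monomial}
There are coordinates $x_1,\dots,x_n\in R$ and a rational polyhedral cone $\cC\subseteq\RR^n_{\geq0}$ such that $\Sigma_x=\{v_w: w\in\cC\cap\QQ^n\}$.
\end{thm}

We need three lemmas. The last one contains the main argument.

\begin{lemma}\label{lem:change}
Let $(x_i)$ and $(x_i')$ be formal coordinate systems. There is a permutation $\pi$ such that $v_w(x_i')\leq w_{\pi(i)}$ for all $w$. If $\sum v_w(x'_i)\geq\sum w_i$, then $v_w$ is also monomial in $(x'_i)$, with weights $w_{\pi(i)}$.
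\end{lemma}

\begin{proof}
Choose $\pi$ so that all $\partial x_i'/\partial x_{\pi(i)}$ are units. Under the last assumption, the automorphism $x_{\pi(i)}\mapsto x_i'$ maps each ideal $\{v_w\geq s\}$ into itself, hence onto itself.
\end{proof}

\begin{lemma}\label{lem:restrict}
Let $\hat v$ be a compatible monomial valuation on $\widehat R$. Let $L\supseteq k$ be a subfield over which $\Frac R$ is separable and such that $\Omega^1_L$ is $\xi$-stable. Then $v=\hat v|_L$ is a compatible valuation, and $v=\hat v$ on $\Omega^1_L$.
\end{lemma}

\begin{proof}
The valuation $v$ is discrete or trivial. Let $f_1,\dots,f_r\in L$ lift a homogeneous $p$-basis of $\gr_vL$. Then $L^p(f_1,\dots,f_r)$ is dense in $L$. As $\hat v(dg)\geq v(g)$, we get $dg\wedge df_1\cdots df_r=0$ for all $g\in L$. So $r=\operatorname{trdeg}L$, and $v$ is a valuation in our sense.

Let $\eta=\dlog f_1\cdots\dlog f_r$ and write $\xi\eta=h\eta$. Since $\Car(h\eta)=\eta$, we have $0\geq v(h)\geq(p-1)\hat v(\eta)$. On the other hand, $\hat v(\dlog f_i)\geq0$. Hence $\hat v(\eta)=0$, so the two valuations agree on $\Omega^1_L$.
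\end{proof}

\begin{lemma}\label{lem:finite}
Finitely many elements of $\Sigma_x$ are monomial in a common coordinate system of $R$.
\end{lemma}

\begin{proof}
We normalize all valuations to have value group $\ZZ$. By induction, let $v_1,\dots,v_r$ be monomial in $(x_i)$, and let $v\in\Sigma_x$. The sum of the numbers $w_i=v(x_i)$ is at most $v(dx_1\cdots dx_n)$, which does not depend on the coordinates. Choose $(x_i)$, subject to the condition on $v_1,\dots,v_r$, so that this sum is maximal. We show that it attains the bound. The initial forms $\bar x_i\in\gr_v\Frac R$ are then algebraically independent, so $v$ is monomial.

Assume $w_1\leq\dots\leq w_n$ and put $W_j=w_1+\dots+w_j$, so that $v\geq W_j$ on $\Omega^j_R$. Let $j$ be maximal such that the set
\[
\mathscr I=\{I:\ |I|=j,\ v(dx_I)=W_j\}
\]
is nonempty. Suppose that $j<n$. Then
\begin{equation}\label{eq:gap}
v>W_{j+1}\quad\text{on }\Omega^{j+1}_R .
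\end{equation}
Choose a valuation $u$ of $k(v)$, of arbitrary rank and with residue field $k$, whose ring $O_u$ dominates the image of $R$. Extend $u$, by means of any basis, to the $k(v)$-vector space of initial $j$-forms of degree $W_j$. Choose $I\in\mathscr I$ with $u(\overline{dx_I})$ minimal and, subject to this, with $\sum_lv_l(dx_I)$ maximal. Put $\omega=\overline{dx_I}$, and let $f$ be a coordinate outside $I$ of weight $w_{j+1}$.

\medskip
\emph{Step 1: expansion of $\bar f$.} We claim that for every $q$
\begin{equation}\label{eq:expand}
\bar f=\sum_{b\in[0,q)^I}\bar x^b f_{b,q}^{\,q},
\end{equation}
where $f_{b,q}$ has degree $(w_{j+1}-w\cdot b)/q$ and $f_{b,q}\,\omega$ is the class of
\[
\alpha_{b,q}=\kappa^e(f\,x^{q-1-b}dx_I)\in\Omega^j_R .
\]
Indeed, let $g$ be homogeneous of degree at most $w_{j+1}$, and suppose that $g\omega$ is the class of some $\alpha\in\Omega^j_R$. By \eqref{eq:gap}, $dg\wedge\omega=0$. Hence $g=\sum_{b\in[0,p)^I}\bar x^bg_b^p$, and $g_b\omega=\Car(\bar x^{p-1-b}g\omega)$ is the class of $\kappa(x^{p-1-b}\alpha)$ by Lemma~\ref{lem:val}(a). The claim follows by induction on $e$.

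Let $q>w_{j+1}$. The degree of a nonzero $f_{b,q}$ is an integer less than $1$, and it is nonnegative because $v(\alpha_{b,q})\geq W_j$. So it is zero, that is, $w\cdot b=w_{j+1}$. Writing $\alpha_{b,q}=\sum a_Jdx_J$, we get $f_{b,q}\,\omega=\sum_{J\in\mathscr I}\bar a_J\,\overline{dx_J}$, where $\bar a_J$ is the image of $a_J$ in $k(v)$. By the choice of $I$, we have $f_{b,q}\in O_u$.

Suppose moreover that $v_l(x^b)<v_l(f)$ for some $l$, and let $q$ be large compared with $b$. By Lemma~\ref{lem:val}(a) and integrality, $v_m(\alpha_{b,q})\geq v_m(dx_I)$ for all $m$, with strict inequality for $m=l$. If $a_J$ is a unit, then $\sum_mv_m(dx_J)>\sum_mv_m(dx_I)$. For such $J\in\mathscr I$ we therefore have $u(\overline{dx_J})>u(\omega)$. Hence $u(f_{b,q})>0$ in this case.

\medskip
\emph{Step 2: a change of coordinates.} Write $x_I=(z,y)$, where $z$ are the variables of weight zero. By \eqref{eq:expand}, $\bar f=\sum_cP_c\,\bar y^c$ is a finite sum. The coefficients $P_c$ do not depend on large $q$, because the $\bar x_I$ are $p$-independent. So they lie in the ring $B=\bigcap_qO_u^{\,q}[\bar z]$.

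Reducing coefficients to the residue field of $u$ gives compatible homomorphisms $O_u^{\,q}[\bar z]\to k[z]/(z_i^q)$, hence a homomorphism $\tau\colon B\to k[[z]]$. The ring $B$ contains the henselization $k\{z\}$, on which $\tau$ is the inclusion. Also $B$ is algebraic over $k[z]$: it is killed by all Hasse derivatives in variables completing $\bar z$ to a separating transcendence basis of $k(v)$. Hence $\tau$ is injective and its image consists of algebraic power series. Therefore $B=k\{z\}$.

Put $g=\sum P_c(z)y^c\in R$. Then $v(f-g)>v(f)$. By the last paragraph of Step~1, every monomial $x^b$ occurring in $g$ satisfies $v_l(x^b)\geq v_l(f)$ for all $l$. By Lemma~\ref{lem:change}, all $v_l$ remain monomial when $f$ is replaced with $f-g$. This contradicts the maximality of $\sum w_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monomial}]
Each $v\in\Sigma_x$ is monomial, so it extends to $\widehat R$, and its weights are well defined up to order. By Lemma~\ref{lem:finite} and compactness, we can choose weight vectors $w(v)$ so that on every finite set $S\subseteq\Sigma_x$ they are realized by one coordinate system. Let
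\[
J_i^S=\{f\in\fm\widehat R:\ v(f)\geq w_i(v)\text{ for all }v\in S\}.
\]
Since $\widehat R$ is linearly compact, $\bigcap_SJ_i^S$ has the same image in $\fm/\fm^2$ as $J^S_i$ for large $S$. So there are formal coordinates $\hat x_i\in\bigcap_SJ_i^S$. By Lemma~\ref{lem:change}, all $v\in\Sigma_x$ are monomial in them.

Let $\cC$ be the cone of compatible weights for $(\hat x_i)$. By Lemmas~\ref{lem:restrict}, \ref{lem:finite} and \ref{lem:change}, every rational point of $\cC$ is the extension of an element of $\Sigma_x$. Let $S$ be a finite set of generators of $\cC$. The ideals $J_i^S$ are extended from $R$, so there are $x_i\in J_i^S\cap R$ congruent to $\hat x_i$ modulo $\fm^2$. Then $v_w(x_i)\geq w_i$ for all $w\in\cC$, and we conclude by Lemma~\ref{lem:change}.
\end{proof}

Centers are compatibly split by $\sigma$, so there are only finitely many of them \cite[Theorem~5.8]{Schwede}. Take an \'etale neighborhood $U$ of $x$ on which the $x_i$ define an \'etale map to $\bA^n$. Remove from $U$ the centers and the components of coordinate strata which miss $x$. The compatible valuations centered on $U$ are then exactly the $v_w$ with $w\in\cC$. We call such a $U$ a \emph{chart}. By Lemma~\ref{lem:change}, the integral linear structure of $\cC$ does not depend on the coordinates.

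\begin{cor}\label{cor:center}
\begin{enumerate}[(a)]
\item A center of minimal dimension is smooth and inherits a Cartier section.
\item Independent fixed forms in $\Omega^1_R$ remain independent at $x$ after restriction to the center of any $v\in\Sigma_x$.
\end{enumerate}
\end{cor}

\begin{proof}
The center of $v_{w+w'}$ is the intersection of those of $v_w$ and $v_{w'}$, so a minimal center has a single branch at each point. The conormal bundle of the center of $v_w$ is spanned by the $dx_i$ with $w_i>0$. It is $\xi$-stable, and $\xi$ is nilpotent on it because it increases positive weights. Both assertions follow.
\end{proof}

\section{Linearization}

\subsection{Centers of mass}\label{ss:mass}

We use a version of the Tschirnhaus transformation. Let $B$ be an $\FF_p$-algebra and let $\Xi=H\,dy$ be a relative $c$-form on $B[y_1,\dots,y_c]$. Write $\rho(\Xi)\in B$ for the coefficient of $(y_1\cdots y_c)^{q-1}$ in $H$. For $\deg H<c(q-1)+q$, the map $\rho$ computes the $e$-fold relative Cartier operator. Hence an affine substitution $y'=ay+\eta$, with $a\in GL_c(B)$, multiplies it by $\det(a)^{-q}$. Consequently, if $\deg H\leq c(q-1)$ and $\rho(\Xi)$ is a unit, then the elements
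\begin{equation}\label{eq:mass}
y_i^\natural=y_i-\rho(y_i\Xi)/\rho(\Xi)
\end{equation}
transform linearly: $y'^\natural=ay^\natural$.

We apply this when the $y_i$ are part of a coordinate system and $\Xi$ comes from $\xi^e(dy)$. The coefficient of $(y_1\cdots y_c)^{q-1}dy$ in the Taylor expansion of $\xi^e(dy)$ is $1$. This follows from $\Car^e\xi^e=\mathrm{id}$ on setting the other coordinates equal to zero.

\subsection{Graded polynomial algebras}

Let $S$ be a smooth variety and let $T$ be a torus. Let $\cR$ be an $\cO_S$-algebra graded by the characters of $T$. Assume that $\cR$ is \'etale locally a polynomial algebra in homogeneous variables whose degrees lie in an open half-space.

\begin{prop}\label{prop:graded}
Let $\xi$ be an invariant Cartier section on $Y=\Spec\cR$, and let $\cW$ be a set of invariant compatible valuations trivial on $k(S)$. \'Etale locally on $S$ there are homogeneous subbundles $V_\tau\subseteq\cR$ with $\cR=\Sym(\bigoplus V_\tau)$, such that all extensions of the valuations in $\cW$ are monomial in frames of the $V_\tau$, with constant weights on each $V_\tau$.

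Once a large $q$ is fixed, the collection $\{V_\tau\}$ is canonically determined by the grading, by $\cW$, and by the map which $\xi$ induces on $\Omega^1_{Y/S}$. If $\cW=\emptyset$, then the $V_\tau$ are indexed by their degrees and are defined over $S$.
\end{prop}

\begin{proof}
Add to $\cW$ the trivial valuation and all twists. Every element has a twist centered along the zero section. Apply Theorem~\ref{thm:monomial} to these twists at a point of the zero section. We may replace each coordinate by one of its homogeneous components so that they still form a coordinate system. This does not decrease invariant valuations. By Lemma~\ref{lem:change}, we obtain homogeneous variables of $\cR$ in which all extensions of elements of $\cW$ are monomial. Call such variables \emph{adapted}. The \emph{type} of a variable $y$ is the function $v\mapsto v(y)$. By the same lemma, the types do not depend on the adapted variables.

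For the variables $y_1,\dots,y_c$ of one type, let $\Xi=H\,dy$ be the image of $\xi^e(dy)$ when $\cO_S$ and all the other variables are treated as constants. Call the variables \emph{centered} if $\rho(y_i\Xi)=0$ for all types and all $i$. It suffices to show that centered adapted variables exist and are unique up to linear changes within each type.

Take a general positive combination of finitely many of the weight vectors, and twist it so that it is negative on all variables. Its negative $d$ is a positive degree function which separates the types and satisfies $d(\xi\alpha)\leq pd(\alpha)$. Two adapted systems are related by substitutions $y'=ay+\eta$, where $a\in GL_c(\cO_S)$ and $\eta$ is a polynomial in the variables $z$ with $d(z)<d(y)$.

By compatibility, $\deg_yH\leq c(q-1)$ and $\rho(\Xi)\in\cO_S$, so $\rho(\Xi)=1$. Moreover $v(\rho(y_i\Xi))\geq v(y_i)$ for all $v\in\cW$. So $\rho(y_i\Xi)$ is homogeneous, involves only variables of smaller degree $d$, and the variables \eqref{eq:mass} are again adapted.

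We center the types in decreasing order of $d$, working modulo the variables already treated. Later steps do not affect earlier ones, which gives existence. For uniqueness, consider a substitution $y'=ay+\eta$. It replaces $\Xi$ by $\det(a)^q\Xi$ plus terms coming from forms with a factor $dz$ or a factor in $\Omega^1_S$. The latter terms vanish, because $\Omega^1_S$ is $\xi$-stable. In the former, the coefficient of $dy$ has degree in $y$ at most
\[
q(c-1)+q\,d(z)/d(y)-c,
\]
which is less than $c(q-1)-1$ for large $q$. So they do not affect \eqref{eq:mass}, and $y'^\natural=ay^\natural$.
\end{proof}

\subsection{Formal neighborhoods of curves}

Let a torus $T$ act on a smooth variety $Y$ with an invariant Cartier section. Let $C$ be a smooth projective curve and let $\gamma\colon C\to[Y/T]$ be a morphism, that is, an equivariant map to $Y$ from a $T$-torsor $P\to C$.

\begin{prop}\label{prop:curve}
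There is a compatible formal monomial valuation $v$ at a point of $Y$ with the following properties. It is nontrivial if $\gamma^*T_Y$ is not nef, and $v(L)>0$ for every invariant effective divisor $L$ with $\deg\gamma^*\cO_Y(L)<0$.
\end{prop}

\begin{proof}
Let $\cA$ be the completion of $Y\times^TP\to C$ along the section $\gamma$. Let $I$ be the ideal of the section and put $V=I/I^2=\gamma^*\Omega^1_Y$. By invariance, $\xi$ acts on $\Omega^1_{\cA/C}$.

After a finite cover of $C$, we have $V=\bigoplus V_s$ with $V_s$ strongly semistable of integral slope $s$. Indeed, the Harder--Narasimhan filtration of a Frobenius pullback has strongly semistable quotients \cite[Theorem~2.7]{Langer}, and further pullbacks split it. Tensor, symmetric and exterior products of such bundles are strongly semistable \cite{RR}. We use local coordinates $x_i$ of $\cA$ over $C$ whose linear parts are frames of the $V_s$, and we write $s_i$ for the slope of $x_i$. Our aim is an atlas whose transition functions preserve the monomial filtration with weights $\max(s_i,0)$.

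For $\varepsilon>0$, an \emph{$\varepsilon$-atlas} is one whose transition functions preserve the monomial filtration $v_\varepsilon$ with weights $\max(s_i,\varepsilon)$. For large $\varepsilon$ every atlas has this property. Given an $\varepsilon$-atlas, the piece of weight $m$ of $G=\gr_{v_\varepsilon}\cA$, or of $\gr_{v_\varepsilon}\Omega^c_{\cA/C}$, has maximal slope at most $m$. One sees this by filtering it by the powers of $I$.

\medskip
\emph{Step 1: linearizing $G$.} We modify an $\varepsilon$-atlas, without changing $v_\varepsilon$, so that the transition functions of $G$ become linear. They are already linear on the variables of weight $\varepsilon$. The variables $y_1,\dots,y_c$ of slope $s>\varepsilon$ transform in $G$ by $y'=ay+\eta$, where $\eta$ lies in the subalgebra $G'$ generated in weights less than $s$.

By descending induction, the variables of larger slope generate a globally defined ideal of $G$, and we work modulo this ideal. The map $\xi^e$ induces a homomorphism
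\[
F^{e*}\det V_s\longrightarrow\Omega^c_{\cA/C}/I^{[q]}\Omega^c_{\cA/C}.
\]
Its source has degree $qcs$, so its image has weight at least $qcs$. Take the part of weight $qcs$ and regard it as a relative form $\Xi=H\,dy$ over $B=G'/(G'_+)^{[q]}$. Then $\deg_yH\leq c(q-1)$ and $\rho(\Xi)=1$. The form $\Xi$ is defined only modulo the $y_i^q$, which does not affect \eqref{eq:mass}. For $q>s/\varepsilon$, the algebras $B$ and $G'$ agree in weight $s$. So \eqref{eq:mass} gives the required change of variables.

\medskip
\emph{Step 2: letting $\varepsilon$ tend to zero.} After Step~1, each nonlinear monomial in a transition function has strictly larger weight than the variable it contributes to. Consider the differences of these weights as piecewise linear functions of $\varepsilon$, for all variables and all monomials of order at least two. On an interval $[\delta,\infty)$ with $\delta>0$, all but finitely many of these functions are positive. So the boundary points of their zero sets form a discrete subset of $(0,\infty)$. Our atlas remains an $\varepsilon'$-atlas down to the next such point. Repeating Step~1, we obtain $\varepsilon$-atlases for a sequence $\varepsilon\to0$.

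For $s\in\ZZ$ and $\varepsilon<1/m$, the ideal $\{v_\varepsilon\geq s\}+I^m$ is the monomial ideal for the weights $\max(s_i,0)$, modulo $I^m$. It is therefore unchanged by all later steps. In the limit over $m$ we get a multiplicative filtration $v$ of $\cA$. It is monomial with weights $\max(s_i,0)$ in any local coordinates $x_i$ of the above kind with $v(x_i)\geq\max(s_i,0)$, as one checks modulo each $I^m$.

\medskip
\emph{Step 3: conclusion.} Regard $\xi$ as a global section of $F^*T_{\cA/C}\otimes\Omega^1_{\cA/C}$. A term $x^a\,F^*\partial_i\otimes dx_j$ of negative weight has $s_i>0$, so its slope is at most its weight and is negative. If $\xi$ had negative weight, then its leading part, first for $v$ and then for the powers of $I$, would be a nonzero section of a bundle with negative slopes. Hence $v$ restricts to a compatible valuation on each closed fiber. It is nontrivial if some $s_i>0$. The same argument applied to the equation of $L$ gives $v(L)\geq-\deg\gamma^*\cO_Y(L)$.
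\end{proof}

Taking $T$ trivial and using Lemma~\ref{lem:restrict}, we obtain the following.

\begin{cor}\label{cor:nef}
Let $X$ be smooth and proper with a Cartier section. An effective divisor containing no center is nef. If there are no centers, then $T_X$ is nef.
\end{cor}

\section{A projective model}

Let $X$ be smooth and proper with a Cartier section $\xi$. If $\hX\to X$ is a normal modification with compatible exceptional divisors, then $\xi$ is regular on the smooth locus of $\hX$ by Lemma~\ref{lem:val}(b). On such models, sheaves of forms and of vector fields are understood to be reflexive.

\begin{thm}\label{thm:model}
There is a birational morphism $\pi\colon\hX\to X$, with $\hX$ projective and $\QQ$-factorial, which has the following properties.
\begin{enumerate}[(a)]
\item Over each chart, $\pi$ is pulled back from the toric modification of $\bA^n$ given by a simplicial fan. The cone $\cC$ is a union of cones of this fan and contains all the new rays.
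\item Let $D_1,\dots,D_r$ be the compatible prime divisors on $\hX$. Each cone has at most one ray belonging to a given $D_i$.
\item Put $\widehat D=\sum D_i$. The divisor of $\det\xi$ on $\hX$ is $(p-1)(\widehat D+\sum c_j\Delta_j)$, where $c_j>0$ and the $\Delta_j$ are nef prime divisors not contained in $\widehat D$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Construction.} By Chow's lemma there is an ideal $\mathfrak b$ with $\Bl_{\mathfrak b}X$ projective. In a chart, consider the rational polyhedron
\[
\Pi=\Big\{m\in\RR^n_{\geq0}:\ \langle m,w\rangle\geq v_w(\mathfrak b)+\textstyle\sum_iw_i\ \text{ for all }w\in\cC\Big\}.
\]
The monomial ideals of the multiples of $\Pi$ are defined by conditions on compatible valuations, so they glue. The $\Proj$ of their sum is a modification $X_1\to X$, given in each chart by the normal fan of $\Pi$.

Let $w\in\cC$, and let $m$ be an exponent occurring in $\mathfrak b$ with $\langle m,w\rangle=v_w(\mathfrak b)$. Then $w$ attains its minimum on $\Pi$ at $m+(1,\dots,1)$, which lies in the open orthant. So the smallest cone of the fan containing $w$ lies in $\cC$, and $v_w(\mathfrak b)$ is linear on it. In particular, $\cC$ is a union of cones. Being convex, it meets each cone in a face.

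For $d=n,n-1,\dots,1$ in turn, perform the star subdivisions at the barycenters of the $d$-dimensional cones of $X_1$ contained in $\cC$. At each stage a cone contains at most one of these barycenters. So the subdivision is the $\Proj$ of the algebra of ideals $\{f:v(f)\geq l\text{ for all these barycenters }v\}$, $l\geq0$, and it glues. Let $\hX$ be the result. Its cones are simplicial. They are spanned by coordinate rays outside $\cC$ and by barycenters with distinct values of $d$. Since $d$ is the codimension of the center on $X_1$, we obtain (a) and (b).

Consider the generic point of the center of $v_w$ on $\hX$. With $m$ as above, $x^{-m}\mathfrak b$ is regular there and has value zero, so $\mathfrak b\cO_{\hX}$ is invertible at this point. Likewise the determinant of $\xi$ on $\dlog x_1\cdots\dlog x_n$ is a unit there. So the $\Delta_j$ contain no center on $\hX$.

\medskip
\emph{Nefness.} We claim that an effective divisor $L$ on $\hX$ containing no center is nef. This gives (c). Put
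\[
Y=\Spec_{\hX}\bigoplus_{a\in\ZZ^r}\cO_{\hX}\big(\textstyle\sum a_iD_i\big)\,t^a .
\]
Over a cone, $Y$ is \'etale over a toric variety whose monoid is defined by inequalities $\langle m,w^{(i)}\rangle+a_i\geq0$, for distinct indices $i$ by (b), and by some of the inequalities $m_j\geq0$. Hence $Y$ is smooth. The torus $T=\GG_m^r$ acts properly on $Y$ with quotient $\hX$.

Setting $\xi(\dlog t_i)=\dlog t_i$ extends $\xi$ to $Y$. Indeed, this extension is regular in codimension one because the $D_i$ are compatible. Every curve on $\hX$ has a finite cover which lifts to $[Y/T]$. If $L$ were not nef, Proposition~\ref{prop:curve} and Lemma~\ref{lem:restrict} would give a compatible valuation of $K$ with $v(L)>0$. This proves the claim.

\medskip
\emph{Projectivity.} The map $\hX\dashrightarrow\Bl_{\mathfrak b}X$ is defined at the generic points of the finitely many centers, and the closure of its graph is projective. So these points lie in an affine open subset of $\hX$. Its complement is a divisor $L$. For any Cartier divisor $L'$ and $l\gg0$, the system $|L'+lL|$ has a member containing no center. Thus $L$ lies in the interior of the nef cone. By Kleiman's criterion, which holds on complete $\QQ$-factorial varieties \cite[Chapter~IV, \S2]{Kleiman}, $L$ is ample.
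\end{proof}

Let $\cT=\pi_*T_{\hX}(-\log\widehat D)$. In a chart, this is the sheaf of fields $\sum a_i\partial_i$ with $v_w(a_i)\geq w_i$ for all $w\in\cC$. Call an infinitesimal automorphism of $X$ \emph{admissible} if in each chart it preserves the ideals $\{v_w\geq s\}$ for $w\in\cC$. It is enough to check this on the images of the coordinates. Hence admissible automorphisms lift locally along small extensions of Artin rings, and the liftings form a torsor under $\cT$.

\section{Simply connected varieties}\label{s:sc}

In this section $X$ is a smooth proper variety with a Cartier section $\xi$, satisfying
\begin{equation}\tag{$*$}\label{star}
\pi_1(X)=1\quad\text{and}\quad H^0(X,\Omega^1_X)=0 .
\end{equation}

\begin{thm}\label{thm:sc}
The variety $X$ is toric, for a torus which preserves all compatible valuations.
\end{thm}

The case without centers is covered by the following result.

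\begin{thm}[{Kanemitsu--Watanabe \cite[Theorem~1.10]{KW}}]\label{thm:KW}
A smooth projective $F$-liftable variety with nef tangent bundle has a finite \'etale Galois cover whose Albanese morphism is a smooth morphism onto an ordinary abelian variety, with products of projective spaces as fibers.
\end{thm}

\subsection{The effective cone}

\begin{lemma}\label{lem:eff}
Let $\hX\to X$ be a normal modification with compatible exceptional divisors, with $\hX$ projective and $\QQ$-factorial. Then the pseudoeffective cone of $\hX$ is generated by the components of the divisor of $\det\xi$.
\end{lemma}

\begin{proof}
Let $\nu\colon X'\to\hX$ be the normalization in the splitting field of $M$. By Lemma~\ref{lem:fixed}(a), the elements of $M^\vee$ are sections of $\nu^*T_{\hX}$ in codimension one. Let $M_0\subseteq M$ be the annihilator of those which vanish along some divisor of $X'$. By Lemma~\ref{lem:fixed}(c), $M_0$ is unramified and consists of regular forms along every divisor of $X$. By purity and \eqref{star}, $M_0=0$. So $M^\vee$ has a basis $\theta_1,\dots,\theta_n$ such that $\theta_i$ vanishes along a prime divisor $\Gamma_i\subseteq X'$. Each $\Gamma_i$ lies over the divisor of $\det\xi$.

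Suppose that the lemma is false. By Straszewicz's theorem, the pseudoeffective cone has an exposed ray $\RR_{\geq0}P$ containing no component of the divisor of $\det\xi$. Let $\beta$ be a linear form which vanishes on this ray and is positive on the rest of the cone.

Let $L$ be a Cartier divisor with $N=h^0(L)>0$. Filter $H^0(L)\otimes\cO$ by the order of vanishing along the diagonal. The graded pieces are subsheaves of $\Sym^l\Omega^1\otimes L$, say of rank $r_l$. Their determinants give a nonzero section of
\[
L^{\otimes N}\otimes\bigotimes\nolimits_l\textstyle\bigwedge^{r_l}\Sym^l\Omega^1 .
\]
Apply the injection $\nu^*\Omega^1\to\bigoplus\cO(-\Gamma_i)$ defined by the $\theta_i$. We find that $N\nu^*L-\sum m_i\Gamma_i$ has a nonzero section for some $m_i\geq0$ with $\sum m_i=\sum lr_l$. As $r_l\leq\binom{l+n-1}{n-1}$, we have $\sum lr_l\geq cN^{1+1/n}-N$ for a constant $c>0$. Since $\beta(\nu_*\Gamma_i)>0$, it follows that $N^{1/n}\leq c'(\beta(L)+1)$. Hence
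\begin{equation}\label{eq:vol}
\vol(L)\leq c''\beta(L)^n
\end{equation}
for every big class $L$.

A prime divisor $\Gamma$ of $\hX$ which is not compatible is not exceptional, and it is the only pole of the nonconstant function $g_\Gamma$ by Lemma~\ref{lem:val}(b). So a multiple of $\Gamma$ is mobile. Compatible divisors are components of the divisor of $\det\xi$. Therefore the extremal class $P$ is a limit of mobile $\QQ$-divisors. Passing to their moving parts on a blow-up gives
\[
\vol(P+\varepsilon H)\geq n\varepsilon^{n-1}P\cdot H^{n-1}
\]
for an ample $H$. For small $\varepsilon$ this contradicts \eqref{eq:vol}.
\end{proof}

\subsection{A one-parameter group}

\begin{lemma}\label{lem:vanish}
Let $W$ be a normal projective $\QQ$-factorial variety with a Cartier section on its smooth locus, and let $D=\sum D_i$ be a sum of distinct compatible prime divisors. Suppose that $-(K_W+D)\equiv\sum c_j\Delta_j$, with $\Delta_j$ nef and $c_j>0$. Suppose also that a $\QQ$-divisor $H=\sum a_iD_i+\sum b_j\Delta_j$ is ample, and put $E=\sum_{a_i<0}D_i$. Then $H^1(W,T_W(-\log D)(-E))=0$.
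\end{lemma}

\begin{proof}
Put $N=-(K_W+D)$ and $\cE=\Omega_W^{\dim W-1}(\log D)$, so that the sheaf in question is $\cE(N-E)$. Let $m$ be large and divisible, and let $q\gg m$. By Lemma~\ref{lem:val}(a), we have maps
\[
\cE(N-E)\xrightarrow{\ \xi^e\ }F^e_*\,\cE\big(qN+\textstyle\sum ma_iD_i\big)\xrightarrow{\ \kappa^e\ }\cE(N-E)
\]
whose composite is the identity. Write $q=q_0+q_1$, with $q_0$ bounded and $q_1N$ Cartier. The Cartier divisor $q_1N+\sum ma_iD_i$ is numerically the sum of $mH$ and a nef divisor. Fujita's vanishing theorem \cite{Fujita}, applied to the finitely many sheaves $\cE(q_0N)$, shows that the middle term has no higher cohomology.
\end{proof}

\begin{prop}\label{prop:Gm}
If $X$ has a center, then $\GG_m$ acts nontrivially on $X$, preserving all compatible valuations.
\end{prop}

\begin{proof}
Take $\hX$ as in Theorem~\ref{thm:model}. By Lemma~\ref{lem:eff}, there is an ample divisor $H=\sum a_iD_i+\sum b_j\Delta_j$ with all $a_i>0$. Lemma~\ref{lem:vanish} gives $H^1(X,\cT)=0$. So every global section of $\cT$ extends to an admissible automorphism over $k[[t]]$.

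Let $G\subseteq\Aut(X)$ be the reduced identity component of the stabilizer of all compatible valuations. We have shown that $H^0(X,\cT)\subseteq\operatorname{Lie}G$. The group $G$ is affine by the Nishi--Matsumura theorem, because the Albanese variety of $X$ is trivial. It therefore suffices to find a section of $\cT$ which is not nilpotent.

\medskip
\emph{Case 1: some numerical relation between the $D_i$ and the $\Delta_j$ involves a $D_i$.} Perturb $H$ and add a suitable multiple of the relation. We get an ample divisor with exactly one negative coefficient $a_i$, say that of $E$. By Theorem~\ref{thm:model}(b), $E$ corresponds to a single primitive vector $w$ in each cone in which it appears. The local fields $\sum w_ix_i\partial_i$ all act on $\gr_EK$ by multiplication by the degree. So they differ by sections of $T_{\hX}(-\log\widehat D)(-E)$. By Lemma~\ref{lem:vanish}, a global section of $\cT$ acts in the same way. It is not nilpotent.

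\medskip
\emph{Case 2: there is no such relation.} The coefficient of $D_1$ is then a well-defined linear form on divisor classes, and it is nonnegative on effective classes by Lemma~\ref{lem:eff}. So no class $m\Delta_j-D_1$ is effective.

Taking residues at a place of $K^s$ over $D_1$ defines a nonzero $\theta\in M^\vee$. Let $\Gamma$ be one of the $\Delta_j$. The function $\theta(g_\Gamma)$ is integral along all divisors of $\hX$ other than $\Gamma$. It vanishes at the chosen place, because $dg_\Gamma$ is regular there. If it were nonzero, its norm would make some $m\Gamma-D_1$ effective. Hence the span $N\subseteq M^\vee$ of the conjugates of $\theta$ kills $g_\Gamma$.

We claim that $N$ is unramified along $\Gamma$. Extend its elements to $Y_\Gamma$ by letting them kill $s$. Since they kill $g_\Gamma$, the extensions still satisfy $\theta(\xi\alpha)=\theta(\alpha)^p$. They span a $p$-closed foliation $\cF$ on $Y_\Gamma$ with $\xi$-stable annihilator, and the fixed vectors of $\xi$ on $\cF^\vee$ form the dual of $N$.

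At a general closed point of $\{s=0\}$, choose formal coordinates $z_i$ such that $\cF=\langle\partial_1,\dots,\partial_l\rangle$. Let $h$ be the determinant of $\xi$ on $\cF^\vee$ in the basis $dz_1,\dots,dz_l$. By \S\ref{ss:mass}, the monomial $(z_1\cdots z_l)^{p-1}$ occurs in $h$. But $s$ is killed by $\cF$, so $s\in(z_1^p,\dots,z_l^p,z_{l+1},\dots)$. Hence $s$ does not divide $h$, which proves the claim.

Along all other divisors, $M$ itself is unramified. By purity and \eqref{star}, $\theta$ is defined over $K$. By Lemma~\ref{lem:fixed}(a) it is a section of $\cT$, and $\theta^p=\theta$.
\end{proof}

\subsection{Construction of the torus}

\begin{proof}[Proof of Theorem~\ref{thm:sc}]
We use induction on the dimension. If there are no centers, then $X$ is projective with nef tangent bundle by Theorem~\ref{thm:model} and Corollary~\ref{cor:nef}. By Theorem~\ref{thm:KW} it is a product of projective spaces.

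Otherwise, take the $\GG_m$-action of Proposition~\ref{prop:Gm}. Replace $\xi$ by its invariant component, which sends a form $\alpha$ of weight $i$ to the part of $\xi\alpha$ of weight $pi$. This is again a Cartier section. The valuations which were compatible remain so, since they are invariant. Let $\cW$ be the set of all invariant valuations compatible with the new $\xi$.

By \cite{BB}, the open attracting cell $U\subseteq X$ is an equivariant bundle of affine spaces over a smooth proper fixed component $Z$. By Proposition~\ref{prop:graded}, $U=\Spec\Sym(\bigoplus V_s)$ for vector bundles $V_s$ on $Z$. The varieties $Z$ and $\PP(V_s)$ have Cartier sections by Lemma~\ref{lem:funct}. They have smaller dimension than $X$, and they satisfy \eqref{star} because they are stably birational to $X$. So they are toric.

The torus of $\PP(V_s)$ acts on $Z$, and a subtorus of dimension at least $\operatorname{rk}V_s-1$ acts trivially there. This subtorus acts on $V_s$ with distinct weights. Hence each $V_s$ is a sum of line bundles.

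Pull back to $U$ the universal torsor of $Z$, with group $T_0$. The result is an open subset of an affine space $\bA^m$ with complement of codimension at least two. The torus $T_0\times\GG_m$ acts linearly, with weights in an open half-space. By \S\ref{ss:torsor} applied to $Z$, the map $\xi$ extends invariantly to $\bA^m$. Each $v\in\cW$ has an invariant compatible extension, namely the Gauss extension in a trivialization of the torsor near the center of $v$ on $Z$. By Proposition~\ref{prop:graded}, these extensions are monomial in suitable homogeneous coordinates. In these coordinates let $T=\GG_m^m/T_0$. Then $K=k(T)$, and $T$ preserves every valuation in $\cW$.

A prime divisor of $U$ is either a divisor on $T$ or a $T$-invariant valuation. If $\Gamma$ is a prime divisor outside $U$, then $g_\Gamma$ is $\GG_m$-invariant and regular on $U$, hence constant, hence zero. So $\Gamma$ belongs to $\cW$. We conclude by the next lemma.
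\end{proof}

\begin{lemma}
Let $X$ be a smooth proper model of the function field of a torus $T$. Suppose that every prime divisor of $X$ is a divisor on $T$ or a $T$-invariant valuation. Then $T$ acts regularly on $X$.
\end{lemma}

\begin{proof}
The gradings of $k(T)$ defined by the subgroups $T[q]$ preserve the local rings of all prime divisors of $X$, hence preserve $\cO_X$. So we obtain a point of $\Aut(X)$ over $\widehat\cO_{T,1}$ which agrees with the birational action. Thus the generic point of $T$ acts biregularly. The same is then true of a dense open subset, and such a subset generates $T$.
\end{proof}

\section{The Albanese morphism}\label{s:alb}

\begin{lemma}\label{lem:rcc}
A smooth proper rationally chain connected variety with a Cartier section satisfies \eqref{star}, and hence is toric.
\end{lemma}

\begin{proof}
Let $X$ be any smooth proper variety with a Cartier section. If $H^0(X,\Omega^1_X)\neq0$, then the injective map $\xi$ fixes a nonzero global form $\omega$. It vanishes nowhere by Lemma~\ref{lem:fixed}(b). Write $\omega=\dlog u$ and $\operatorname{div}u=p\Gamma$. The $\mu_p$-torsor $\{s^p=u\}\subseteq Y_\Gamma$ is smooth. It has a Cartier section, because its conormal bundle is spanned by $\omega$. So whenever \eqref{star} fails, there is a nontrivial \'etale cover or $\mu_p$-torsor which is again a smooth proper variety with a Cartier section.

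Now let $X$ be rationally chain connected. Over some finite extension $L/K$, a chain of projective lines joins a $k$-point to the generic point. Such a chain lifts through any tower of these covers, so the function fields in the tower embed into $L$. Hence the process stops at a cover $X'$ satisfying \eqref{star}. By Theorem~\ref{thm:sc} and Riemann--Roch, $1=\chi(\cO_{X'})=\deg(X'/X)\,\chi(\cO_X)$. So $X'=X$.
\end{proof}

\begin{prop}\label{prop:alb}
A smooth proper variety $X$ with a Cartier section has a finite \'etale cover admitting a smooth morphism with toric fibers onto an abelian variety.
\end{prop}

\begin{proof}
The assertion is insensitive to extending $k$, so assume that $k$ is uncountable. We use induction on the dimension. If there are no centers, we conclude by Theorem~\ref{thm:KW} as before. So assume that $X$ has a center.

Let $\phi\colon X^0\to B$ be the maximal rationally chain connected fibration \cite[IV.5.2]{Kollar}. It is a proper morphism from an open subset of $X$, with $\phi_*\cO=\cO$ and with rationally chain connected fibers. A rational curve meeting a very general fiber is contained in it. Let $g=\dim B$.

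By Lemma~\ref{lem:funct}, the fixed forms of $B$ give a submodule $M_B\subseteq M$ of dimension $g$. By Lemma~\ref{lem:fixed}(b), $\phi$ is smooth after shrinking $B$. Its fibers are toric by Lemma~\ref{lem:rcc}. By \cite{dJS}, a proper family over a smooth curve has a section if its geometric generic fiber is smooth and separably rationally connected. So every curve in $B$ lifts to $X$.

\medskip
\emph{Step 1: $M_B$ is unramified and regular on $X$.} Let $X'$ be the normalization of $X$ in the splitting field of $M$. Take a smooth projective curve $C\to X'$ through a given closed point $x'$ and a very general point. Let $\gamma\colon C\to X$ be the induced map, and choose $c\in C$ with $\gamma(c)$ very general. We have $M^\vee\otimes\cO_C\subseteq\gamma^*T_X$. Let $\cF$ and $\mathscr Q$ be the kernel and the image of $\gamma^*T_X\to M_B^\vee\otimes k(C)$. Both contain trivial subsheaves of full rank.

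The deformations of $\gamma\circ F^e$ fixing the image of $c$ have dimension at least $q(\deg\cF+\deg\mathscr Q)-O(1)$. Those which do not change the composite with $\phi$ have dimension at most $h^0(F^{e*}\cF)\leq q\deg\cF+n$. Suppose that $\deg\mathscr Q>0$. Then the composite moves with a fixed point. By bend and break, a projective compactification of $B$ contains a rational curve through $\phi\gamma(c)$. This curve lifts to $X$, contradicting the maximality of $\phi$.

So $\mathscr Q=M_B^\vee\otimes\cO_C$, that is, the elements of $M_B$ give sections of $\gamma^*\Omega^1_X$. By Lemma~\ref{lem:fixed}(b), their values at $x'$ lift to fixed forms over the henselization of $X$. These have the same restrictions to $C$, so they are the original elements of $M_B$.

After replacing $X$ and $B$ by \'etale covers, $M_B$ has a basis $\omega_1,\dots,\omega_g$ of rational forms on $B$ which are regular and everywhere independent on $X$. Since curves lift, the $\omega_i$ are regular on every smooth projective curve mapping rationally to $B$. Testing on general curves transversal to a divisor, we get
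\begin{equation}\label{eq:regular}
\omega_i\in\Omega^1_{O_u}\quad\text{for every divisorial valuation }u\text{ of }k(B).
\end{equation}
A compatible valuation $v$ of $K$ has $v(\omega_1\cdots\omega_g)=0$. By \eqref{eq:regular}, it is trivial on $k(B)$. Thus all centers dominate $B$.

\medskip
\emph{Step 2: an abelian variety over $B$.} Let $Z$ be a center of minimal dimension. By Corollary~\ref{cor:center}(a) and induction, there are a finite \'etale cover $Z'\to Z$ and a smooth morphism $Z'\to A$ with toric fibers onto an abelian variety. Its very general fibers are contracted by $\phi$, so $k(B)\subseteq k(A)$.

By Corollary~\ref{cor:center}(b), the $\omega_i$ are everywhere independent on $Z$. Hence, at a point of $Z\cap X^0$, the coordinates of weight zero for a valuation with center $Z$ can be chosen to include coordinates of $B$. So the components of the intersection of $Z$ with a general fiber of $\phi$ are centers on that fiber. They are toric by Theorem~\ref{thm:sc}, so their preimages in $Z'$ are contracted in $A$. Therefore $k(A)/k(B)$ is finite. The $\omega_i$ form a basis of $\Omega^1_A$, so this extension is separable.

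\medskip
\emph{Step 3: the normalization $Y$ of $X$ in $K\otimes_{k(B)}k(A)$ is \'etale over $X$.} By purity it suffices to consider a prime divisor $\Gamma\subseteq X$. Let $u$ be the restriction of its valuation to $k(B)$. We may assume that $u$ is nontrivial, and we show that $k(A)/k(B)$ is unramified at $u$. Let $u'$ be an extension of $u$ to $k(A)$, with center $a\in A$.

Let $f\in O_u$, and let $\Gamma'$ be a polar component of $f$ on $X$. Then $\Gamma'\neq\Gamma$. Also $\Gamma'$ contains no center, so it is nef by Corollary~\ref{cor:nef}. Let $\mathscr X\subseteq X\times\Spec O_u$ be the closure of the generic fiber of $\phi$. The pullback of $\Gamma'$ to $\mathscr X$ is nef and is supported in the special fiber, which is connected. By Zariski's lemma, applied on a normal projective modification, its support is either empty or the whole special fiber. It misses the center of $\operatorname{ord}_\Gamma$, so it is empty.

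Thus $f$ is regular on $X$ along the image of the special fiber of $\mathscr X$. Extending $u'$ to $k(Z')$, we see that $f$ is regular at a point of $Z'$ over $a$, hence at $a$. So $\cO_{A,a}$ dominates $O_u$. It follows that $a$ has codimension one and that $\cO_{A,a}$ is the ring of $u'$. By \eqref{eq:regular}, $\Omega^1_{A,a}$ is generated by $\Omega^1_{O_u}$. So $u'$ is unramified.

Finally, the rational map $Y\dashrightarrow A$ is a morphism, and it is smooth because the $\omega_i$ are independent. Its general fibers are toric. So all its fibers are rationally chain connected, and they are toric by Lemma~\ref{lem:rcc}.
\end{proof}

\section{Toric fibrations and the Galois group}\label{s:galois}

\subsection{Families of toric varieties}\label{ss:families}

Let $\phi\colon Y\to A$ be a smooth proper morphism with toric fibers onto an abelian variety, and let $\xi$ be a Cartier section on $Y$. Then $\phi$ is the Albanese morphism, and every finite \'etale cover of $Y$ comes from $A$. By Lemma~\ref{lem:funct}, $A$ has a Cartier section. So $A$ is ordinary and $\Omega^1_A$ is spanned by global fixed forms.

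\begin{lemma}\label{lem:trivial}
The morphism $\phi$ is \'etale locally trivial.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:center}(b), the charts of $Y$ can be chosen to include local coordinates of $A$, having weight zero on all of $\cC$. So the model $\widehat Y$ of Theorem~\ref{thm:model} is a product over $A$ in each chart. Its geometric fibers $\widehat F\to F$ are modifications as in Lemma~\ref{lem:eff}, and the divisor of $\det\xi$ restricts to that of the fiber.

Let $H$ be ample on $\widehat Y$. Apply Lemma~\ref{lem:eff} to the geometric generic fiber and average over the Galois group. We find that $H$ is $\QQ$-linearly equivalent on the generic fiber to a divisor $\sum a_iD_i+\sum b_j\Delta_j$ with $a_i>0$. Since all fibers are integral, this holds on every fiber. Lemma~\ref{lem:vanish} now gives $H^1(F,\cT_F)=0$ for each closed fiber $F$, where $\cT_F$ is the sheaf of fields preserving the valuations induced from the charts of $Y$.

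Each infinitesimal neighborhood of $F$ is glued from trivial deformations by automorphisms preserving these valuations. By induction on the order and the vanishing above, it is trivial, compatibly with the lower orders. We conclude by Artin approximation.
\end{proof}

Over an affine \'etale $S\to A$ trivializing $\phi$, the relative Cox algebra $\cR$ is a graded polynomial algebra. As in \S\ref{ss:torsor}, $\xi$ extends to $\Spec\cR$, because $H^1(Y_S,\cO)=0$. The functions $g_\Gamma$ are now unique up to functions on $S$, which does not affect the map on relative forms. Apply Proposition~\ref{prop:graded} to the Gauss extensions of all compatible valuations of $Y$. We obtain canonical subbundles $V_\tau\subseteq\cR$.

After a finite \'etale cover of $A$, the $\PP(V_\tau)$ glue to projective space bundles $\PP_\tau\to A$. By Lemma~\ref{lem:funct} they have canonical Cartier sections. If there is more than one type, we repeat the construction for each $\PP_\tau$, which refines $V_\tau$. This process stops when each $\PP_\tau$ has a single type, so that it has no centers. Its tangent bundle is then nef by Corollary~\ref{cor:nef}.

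\begin{lemma}\label{lem:flat}
A projective space bundle with nef tangent bundle over an ordinary abelian variety $A$ becomes isomorphic to $\PP(\bigoplus L_i)$, with $L_i\in\Pic^0$, after an \'etale isogeny.
\end{lemma}

\begin{proof}
The relative anticanonical bundle is nef, so the associated Azumaya algebra $\cA$ is numerically flat. A numerically flat bundle on an abelian variety is a sum of bundles $L\otimes U_L$, with $L\in\Pic^0A$ and $U_L$ unipotent \cite{MN,Mukai}. As $H^1(A,\cO_A)$ is spanned by the classes of $\ZZ/p$-covers, the $U_L$ become trivial after an \'etale isogeny. After a further one, the group $\Lambda$ generated by the $L$ has no torsion prime to $p$.

The algebra $\cA$ is now $\Lambda$-graded. In other words, it is induced from a torsor under the connected diagonalizable group $G$ with character group $\Lambda$, through a homomorphism $G\to PGL_r$. There is no nontrivial pairing $G\times G\to\GG_m$, so the pullback of the extension $GL_r\to PGL_r$ to $G$ is commutative, hence diagonalizable. Its weight decomposition gives the result.
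\end{proof}

\subsection{Permutation representations}

The next lemma is a variant of the theorem of De Clercq and Florence \cite{DCF} that a power of Frobenius factors through a permutation module. We include a proof in the form we need.

\begin{lemma}\label{lem:perm}
Let $U$ be a finite-dimensional representation of a finite $p$-group $P$ over $k$. If $\Sym U$ has a $P$-invariant $F$-splitting, then $P$ permutes a basis of $U$.
\end{lemma}

\begin{proof}
In this proof, functions and maps are defined on perfections. Call an equivariant map $U^\vee\to U^\vee$ \emph{elementary} if it is a sum of maps $\Tr_H^P(f\otimes u)$, where $H\subseteq P$ is a subgroup and the function $f$ and the vector $u$ are $H$-invariant. An $H$-invariant function on a stable closed subset always has an $H$-invariant extension, namely the $|H|$-th root of the norm of any extension.

We show by noetherian induction that, for $W\subseteq U^\vee$ closed and stable, every equivariant map $\psi\colon W\to U^\vee$ extends to an elementary one. Let $W_0$ be a component of $W$ and let $H$ be its pointwise stabilizer. Choose a function $b$ on $W$ which vanishes on the other components and such that $a=\Tr_H^Pb\neq0$. By induction we may assume that $\psi$ vanishes on $\{a=0\}$. Then $\psi=a^{1/q}\psi'$ with $\psi'$ equivariant, for large $q$, and so $\psi=\Tr_H^P(b^{1/q}\psi')$. The map $b^{1/q}\psi'$ is $H$-invariant and takes values in $(U^\vee)^H$. This proves the claim.

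In particular, the identity of $U^\vee$ is elementary. The splitting gives an equivariant linear projection from the perfection of $\Sym U$ onto $U$. Applying it, we get $\mathrm{id}_U=\sum\Tr_H^P(f\otimes u)$ with $f\in U^H$. So $U$ is a direct summand of a sum of modules $k[P/H]$. These are indecomposable, and the lemma follows by Krull--Schmidt.
\end{proof}

\subsection{Proof of Theorem~\ref{thmi:main}}\label{ss:proof}

\begin{proof}[Proof of $(1)\Rightarrow(2)$]
Let $\xi$ be a Cartier section compatible with the components of $D$. By Proposition~\ref{prop:alb} and \S\ref{ss:families}, there is a finite \'etale Galois cover $Y\to X$ with Albanese morphism $Y\to A$ as above, over which all the bundles $\PP_\tau$ are defined and have the form given in Lemma~\ref{lem:flat}.

Refine the $V_\tau$ once more, by the decomposition of $\bigoplus L_i$ into isotypic parts. Then $\PP_\tau=\PP(U_\tau)\times A$ for vector spaces $U_\tau$. Each $\PP(U_\tau)$ inherits a Cartier section by Lemma~\ref{lem:funct}. All these constructions are canonical, so they are respected by the Galois group.

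Let $P$ be a Sylow $p$-subgroup of the Galois group and let $P_\tau$ be the stabilizer of $\tau$. The action of $P_\tau$ on $\PP(U_\tau)$ lifts to $U_\tau$, since $H^2(P_\tau,k^\times)=0$. By \S\ref{ss:torsor}, the Cartier section extends canonically to the affine cone, so $\Sym U_\tau$ has an invariant $F$-splitting. By Lemma~\ref{lem:perm}, $P_\tau$ permutes a basis of $U_\tau$. Choose such a basis for one $\tau$ in each $P$-orbit and translate it by $P$.

We obtain variables of the local Cox algebras which are well defined up to units of the base and are permuted by $P$. Graded automorphisms of the Cox ring of a smooth complete toric variety act on the variety \cite[Theorem~4.2]{Cox}. So these variables make $Y\to A$ a toric fibration whose torus is normalized by $P$. All compatible valuations are monomial in them, so the preimage of $D$ lies in the boundary. This also proves the conclusion of Conjecture~\ref{conj} for $X$.

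The group $P$ acts freely on $A$, because a nontrivial finite group cannot act freely on a fiber $F$ with $\chi(\cO_F)=1$. Hence $X'=Y/P\to A/P$ is the required toric fibration.
\end{proof}

\begin{proof}[Proof of $(2)\Rightarrow(1)$]
Pull back $X'$ to a split toric fibration $Y\to A$, where $A$ is an ordinary abelian variety which is \'etale and Galois over the base of $X'$. Let $D_Y$ be the toric boundary. The variety $A$ is $F$-liftable \cite[Appendix]{MS}. By \S\ref{ss:torsor} and \S\ref{ss:val}, its Cartier section extends to one on $Y$ compatible with all components of $D_Y$.

This is the only Cartier section with that property. Indeed, the difference of two is a homomorphism $\Omega^1_Y(\log D_Y)\to F_*d\cO_Y$. Its source is an extension of trivial bundles and its target has no sections, so it is zero. Hence the Cartier section descends to a Cartier section $\xi'$ on $X'$.

Let $f\colon X'\to X$ be the given cover. Then $\alpha\mapsto(\deg f)^{-1}\Tr_f\xi'(f^*\alpha)$ is a Cartier section on $X$, and it preserves logarithmic poles along $D$. So $(X,D)$ is $F$-liftable.
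\end{proof}

The last assertion of Theorem~\ref{thmi:main} follows from (2) and Lemma~\ref{lem:rcc}.

\begin{example}\label{ex:ruled}
Let $E$ be an ordinary elliptic curve. Let $X$ be the quotient of $E\times\PP^1$ by $\ZZ/p$, acting by a nontrivial translation on $E$ and by $x\mapsto x+1$ on $\PP^1$. This is the ruled surface of a non-split extension of $\cO$ by itself. It satisfies the conclusion of Conjecture~\ref{conj} for every $p$. It satisfies condition (2) of Theorem~\ref{thmi:main} exactly when $x\mapsto x+1$ preserves a pair of points, that is, when $p=2$. For odd $p$ this recovers the non-liftability shown in \cite[Proposition~6.6]{AWZ2}. The computation in the proof of \cite[Lemma~6.7]{AWZ2} requires $p>2$.
\end{example}

\begin{thebibliography}{BTLM}

\bibitem[AWZ1]{AWZ1} P.~Achinger, J.~Witaszek, M.~Zdanowicz, \emph{Global Frobenius liftability I}, J. Eur. Math. Soc. \textbf{23} (2021); arXiv:1708.03777.

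\bibitem[AWZ2]{AWZ2} P.~Achinger, J.~Witaszek, M.~Zdanowicz, \emph{Global Frobenius liftability II: surfaces and Fano threefolds}, arXiv:2102.02788 (version of February 2021).

\bibitem[BB]{BB} A.~Bia{\l}ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. \textbf{98} (1973).

\bibitem[BTLM]{BTLM} A.~Buch, J.~F.~Thomsen, N.~Lauritzen, V.~Mehta, \emph{The Frobenius morphism on a toric variety}, Tohoku Math. J. \textbf{49} (1997).

\bibitem[Cox]{Cox} D.~Cox, \emph{The homogeneous coordinate ring of a toric variety}, J. Algebraic Geom. \textbf{4} (1995).

\bibitem[DCF]{DCF} C.~De Clercq, M.~Florence, \emph{Smooth profinite groups, I: geometrizing Kummer theory}, arXiv:2009.11130.

\bibitem[dJS]{dJS} A.~J.~de Jong, J.~Starr, \emph{Every rationally connected variety over the function field of a curve has a rational point}, Amer. J. Math. \textbf{125} (2003).

\bibitem[DI]{DI} P.~Deligne, L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. \textbf{89} (1987).

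\bibitem[FP]{FP} O.~Fujino, S.~Payne, \emph{Smooth complete toric threefolds with no nontrivial nef line bundles}, Proc. Japan Acad. Ser. A \textbf{81} (2005).

\bibitem[Fuj]{Fujita} T.~Fujita, \emph{Vanishing theorems for semipositive line bundles}, in Lecture Notes in Math. \textbf{1016}, Springer, 1983.

\bibitem[KW]{KW} A.~Kanemitsu, K.~Watanabe, \emph{Projective varieties with nef tangent bundle in positive characteristic}, Compos. Math. \textbf{159} (2023); numbering as in arXiv:2012.09419.

\bibitem[KSW]{KSW} T.~Kawakami, S.~Sarkar, J.~Witaszek, \emph{Frobenius liftable hypersurfaces}, arXiv:2507.12198.

\bibitem[Kle]{Kleiman} S.~Kleiman, \emph{Toward a numerical theory of ampleness}, Ann. of Math. \textbf{84} (1966).

\bibitem[Kol]{Kollar} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Lan]{Langer} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004).

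\bibitem[MY]{MY} Y.~Matsuzawa, S.~Yoshikawa, \emph{Totally invariant subsets of endomorphisms of projective space}, arXiv:2611.36041.

\bibitem[MN]{MN} V.~B.~Mehta, M.~V.~Nori, \emph{Semistable sheaves on homogeneous spaces and abelian varieties}, Proc. Indian Acad. Sci. Math. Sci. \textbf{93} (1984).

\bibitem[MS]{MS} V.~B.~Mehta, V.~Srinivas, \emph{Varieties in positive characteristic with trivial tangent bundle}, with an appendix by M.~V.~Nori and V.~Srinivas, Compositio Math. \textbf{64} (1987).

\bibitem[Muk]{Mukai} S.~Mukai, \emph{Semi-homogeneous vector bundles on an abelian variety}, J. Math. Kyoto Univ. \textbf{18} (1978).

\bibitem[RR]{RR} S.~Ramanan, A.~Ramanathan, \emph{Some remarks on the instability flag}, Tohoku Math. J. \textbf{36} (1984).

\bibitem[Sch]{Schwede} K.~Schwede, \emph{$F$-adjunction}, Algebra Number Theory \textbf{3} (2009).

\end{thebibliography}

\end{document}
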